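\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{thh}{Theorem}[section]
\newtheorem{df}[thh]{Definition}
\newtheorem{lem}[thh]{Lemma}
\newtheorem{prop}[thh]{Proposition}

\newcommand{\dem}{\noindent{\em Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\gG}{\mathfrak g}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}

\title{Cohomology rings of smooth fibres of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a smooth fibre of a polynomial $f:\CC^n\rightarrow\CC$, with no assumption on $n$, on the degree, or on the behaviour of $f$ at infinity. We prove that the classes of lowest weight in $H^k(V)$ satisfy a positive quadratic relation for the cup product, up to a defect which is bounded in terms of $H^{k+1}(V)$. Every projective manifold has the cohomology (as an algebra with Hodge structure) of a smooth fibre of some polynomial mapping. We show that if one polynomial is enough, then the manifold has no odd cohomology and has signature zero. This leads to a complete classification for curves, for surfaces and for complete intersections. We also get purely topological statements: no smooth hypersurface of any $\CC^n$ is homotopy equivalent to a closed orientable surface of genus at least two, or to a quintic threefold. Finally, we give a negative answer to Bonnet's question on complete intersections at infinity.
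\end{abstract}

\section{Introduction}

Consider a polynomial mapping $F:\CC^n\rightarrow\CC^q$. This paper is about the cohomology rings that its smooth fibres can have. When $F$ behaves well at infinity, the answer is simple. The fibres of a tame polynomial are bouquets of spheres of middle dimension (\cite{Br}). If the leading terms of $F$ define an isolated complete intersection singularity, Bonnet computed the De Rham cohomology of all the fibres from these leading terms (\cite{Bo}). He pointed out that his hypothesis depends on an embedding whereas cohomology does not, and he asked whether every affine curve can be embedded so as to satisfy it. Behind this question lies a more basic one: which varieties are fibres at all, if every embedding is allowed and nothing is assumed at infinity?

If $q$ is free, there is no restriction up to homotopy. Indeed, a smooth quasi-projective variety $X$ is the base of a bundle of affine spaces whose total space is affine (\cite{Jo}). Replace this total space by its normal bundle in some $\CC^r$. We get an affine variety $Y$ with trivial tangent bundle, hence an embedding of $Y$ whose ideal $J$ has $J/J^2$ free, say on $f_1,\dots,f_p$. By Nakayama's lemma there is $e\in J$ with $(1-e)J\subset(f_1,\dots,f_p)$. Then $Y$ is the regular fibre $\{f_1=\dots=f_p=0,\ z(1-e)=1\}$.

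The case $q=1$, for an arbitrary polynomial, has been much studied. The homology of the generic fibre is a direct sum of groups of vanishing cycles (\cite{Br}, \cite{NN}, \cite{DN}). Its weights control the monodromy at infinity (\cite{DS}). The Betti and Hodge numbers of the fibres are bounded in terms of the singularities of the polynomial, including those at infinity (\cite{MM1}, \cite{MM2}). These results concern the additive structure of cohomology. To our knowledge, no smooth variety was known whose homotopy type is not that of a smooth hypersurface in some $\CC^n$. We will show that there are many, and that the cup product detects them.

Cohomology has rational coefficients unless otherwise stated. A {\em smooth hypersurface} is a nonempty set $V=f^{-1}(0)\subset\CC^n$, where $n$ is arbitrary and $f$ is a polynomial such that $df$ does not vanish on $V$. The other fibres of $f$ may have any singularities, and $0$ may be an atypical value. The weights of $H^k(V)$ lie between $k$ and $2k$, so $W_kH^k(V)$ is a pure Hodge structure. We set:
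$$\nu_k(V)=\sum_{j\geq1}\dim\Gr^W_{k+2j}H^{k+1}(V)\ \leq\ b_{k+1}(V).$$
Polarizations are normalized by $Q(Cx,\overline x)>0$ for $x\neq0$, where $C$ is the Weil operator.

\begin{df}
Let $E\subset W_kH^k(V)$ be a Hodge substructure with a polarization $Q$. Let $(e_i)$, $(e'_i)$ be bases of $E$ such that $Q(e_i,e'_j)=\delta_{ij}$. The Casimir class of $(E,Q)$ is the element $\sum_i e_i\cup e'_i$ of $H^{2k}(V)$. It does not depend on the bases.
\end{df}

\begin{thh}\label{main}
Let $V$ be a smooth hypersurface and let $k\geq1$. Then $W_kH^k(V)$ contains a Hodge substructure $E$ of codimension at most $\nu_k(V)$, which has a polarization whose Casimir class is zero.
\end{thh}

For instance, if $b_3(V)=0$ and $H^2(V)$ is of type $(1,1)$, then $H^2(V;\RR)$ has a basis whose squares add up to zero. The statement involves neither $f$ nor $n$. It is most restrictive when $V$ looks like a compact variety.

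\begin{df}
A connected projective manifold $X$ of dimension $m\geq1$ is realizable if there exist a smooth hypersurface $V$ and an isomorphism of graded algebras $H^*(V)\simeq H^*(X)$ which respects the mixed Hodge structures.
\end{df}

\begin{thh}\label{proj}
Let $X$ be a realizable projective manifold of dimension $m$. Then:
\begin{itemize}
\item[(a)] all the odd Betti numbers of $X$ are zero;
\item[(b)] if $m\geq2$, then $b_2(X)\geq2$;
\item[(c)] if $m$ is even, then the signature of $X$ is zero.
\end{itemize}
Moreover a curve is realizable if and only if it is $\PP^1$, and a surface is realizable if and only if $b_1=0$ and $b_2=2$.
\end{thh}

In particular, the only realizable complete intersections are $\PP^1$ and $\PP^1\times\PP^1$. If $X$ is not realizable and a morphism $Y\rightarrow X$ from a smooth variety is a homotopy equivalence, then $Y\times\CC^r$ is not isomorphic to a hypersurface, for any $r$. This applies to the variety of idempotent $a\times a$ matrices of rank $b$ when $a\geq3$ and $0<b<a$, since it is a bundle of affine spaces over a Grassmannian. It also applies to the universal vector extension of an elliptic curve. This last surface is biholomorphic to the hypersurface $\{xyz=1\}$, so the obstruction is an algebraic one.

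In some cases the ring structure determines the weights, and Hodge theory disappears from the statement.

\begin{thh}\label{top}
Let $\Sigma$ be a closed connected oriented manifold of real dimension $2m$, such that $H^2(\Sigma)=\QQ h$ and $h^m\neq0$. If the graded algebra $H^*(\Sigma)$ is isomorphic to the cohomology of a smooth hypersurface, then $b_k(\Sigma)\leq\binom{2m}{k}$ for every $k$.
\end{thh}

Thus the only closed orientable surfaces with the homotopy type of a smooth hypersurface are the sphere and the torus, which are given by $\{x^2+y^2+z^2=1\}$ and $\{xyz=1\}$. The quintic threefold has $b_3=204>20$, and provides a simply connected homotopy type which does not occur. We make no claim about singular fibres, and for $m\geq3$ we only prove that the conditions of theorem \ref{proj} are necessary.

We end with the question of \cite{Bo} in its original form. Give positive integer weights to the variables. Following Bonnet, $F$ is a {\em complete intersection at infinity} if the leading terms of its components generate a radical ideal of height $q$.

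\begin{prop}\label{curves}
Let $Y$ be a smooth connected affine curve which is a fibre of a complete intersection at infinity. Then either $Y$ is isomorphic to $\CC$ or $\CC^*$, or its smooth compactification carries a holomorphic $1$-form with no zero on $Y$. In particular, the plane curve $\{x(x-1)y=1\}$ is not such a fibre, for any embedding and any weights.
\end{prop}

\section{Description of the generic fibre}

From now until section 5, we fix a smooth hypersurface $V=f^{-1}(0)$. In this section we collect what we need on the generic fibre of $f$. Choose a smooth projective compactification $Z$ of $\CC^n$, with normal crossing boundary, on which $f$ extends to a morphism $Z\rightarrow\PP^1$. Choose a finite set $S\subset\CC$ containing $0$ such that this morphism, and its restriction to each stratum of the boundary, is smooth over $U=\CC- S$.

Let $D$ be a small closed disc centred at $0$, and let $t$ be a point of its boundary. We set $V_t=f^{-1}(t)$ and:
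$$H^k=H^k(V_t),\qquad R^k=W_kH^k,\qquad R=\bigoplus_kR^k.$$
Then $R$ is a subalgebra of $H^*$, and $R^k$ is the image of $H^k(\overline{V_t})$, where $\overline{V_t}$ is the closure of $V_t$ in $Z$. For $c\neq0$ in $S$, let $D_c$ be a small disc around $c$ together with a path joining it to $t$. We set $D_0=D$, and we arrange that these sets only meet at $t$. They define monodromy operators $T_c$, which generate the monodromy group $\Gamma$. This group acts on $H^*$ and on $R$ by algebra automorphisms. We write $\TT_c=f^{-1}(D_c)$.

We will use the following standard results.

\begin{itemize}
\item[(H1)] (\cite{De}, \S4.1 and \S4.2) The spaces $R^k$ form a polarizable variation of Hodge structure of weight $k$ on $U$. We fix a polarization $Q$ of it. The $\Gamma$-modules $H^k(\overline{V_t})$ and $R^k$ are semisimple, and every invariant class of $H^k(\overline{V_t})$ comes from $H^k(Z)$. The classes of $R^k$ with a finite $\Gamma$-orbit form a subvariation whose Hodge decomposition is flat (theorem of the fixed part, on a finite cover of $U$).

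\item[(H2)] (\cite{Sc}, \cite{SZ}) Let $H^k_1$ and $R^k_1$ be the generalized eigenspaces of $T_0$ for the eigenvalue $1$, and let $N=\log T_0$ on these spaces. Then $H^k_1$ carries a limit mixed Hodge structure, with weight filtration $M$. The $W_wH^k_1$ are substructures, and $N:H^k_1\rightarrow H^k_1(-1)$ is a morphism. On $\Gr^W_wH^k_1$, the filtration $M$ is the monodromy filtration of $N$ centred at $w$. The form $Q$ polarizes the Hodge structure:
$$P^k=\ker\left(N:\Gr^M_kR^k_1\rightarrow\Gr^M_{k-2}R^k_1\right).$$
If $T_c$ has finite order on $R^k$, the limit of $R^k$ at $c$ is a pure Hodge structure polarized by $Q$, and $T_c$ is an automorphism of it.
\end{itemize}

The contractibility of $\CC^n$ enters through the next two lemmas. Both are known (see \cite{NN} and \cite{DN} for the first one, and \cite{DS}, \S2.4 for the second one), and we recall their short proofs.

\begin{lem}\label{split}
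For $k\geq1$, the restriction $H^k(\TT_c)\rightarrow H^k$ is injective for every $c\in S$, and:
$$\sum_{c\neq0}\rk\left(T_c-1\,|\,H^k\right)\leq\dim\ker\left(T_0-1\,|\,H^k\right).$$
\end{lem}
\dem The union of the $\TT_c$ is homotopy equivalent to $\CC^n$. By excision, the coboundary maps give an isomorphism for every $j\geq0$:
$$\widetilde H^j(V_t)\simeq H^{j+1}(\CC^n,V_t)\simeq\bigoplus_{c\in S}H^{j+1}(\TT_c,V_t).$$
So each of these coboundary maps is onto, and the injectivity follows from the exact sequence of the pair $(\TT_c,V_t)$. For $k\geq 1$, we get $H^k\simeq\bigoplus_cH^k/H^k(\TT_c)$. Hence the dimension of $H^k(\TT_0)$ is the sum of the codimensions of the other $H^k(\TT_c)$. Since $T_c$ is the identity on $H^k(\TT_c)$, the inequality follows. \qed

\begin{lem}\label{noinv}
For $k\geq1$, the only $\Gamma$-invariant class of $R^k$ is zero.
\end{lem}
\dem By semisimplicity, an invariant class of $R^k$ lifts to an invariant class of $H^k(\overline{V_t})$, hence to $H^k(Z)$. But the restriction from $H^k(Z)$ to $H^k(V_t)$ factors through $H^k(\CC^n)=0$. \qed

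\section{The specialization lemma}

We now compare $V$ with the generic fibre. Let $V'$ be the intersection of $V$ with an open ball, so large that the inclusion $V'\subset V$ is a homotopy equivalence. As $f$ is a submersion along the compact closure of $V'$, we may shrink $D$ so that this inclusion extends to an open embedding $V'\times D\rightarrow\TT_0$ over $D$. Restriction to $V'\times\{t\}$ gives a morphism of algebras:
$$\rho:H^*\longrightarrow H^*(V')=H^*(V),\qquad\rho\circ T_0=\rho.$$
If $0$ is an atypical value, $\rho$ need not be injective, nor surjective. The point of the next lemma is that every class which is missed in degree $k$ forces a class of $V$ in degree $k+1$, whose weight has the same parity. The exact sequence in its proof is a form of the variation sequence, which is used for other purposes in \cite{NN} and \cite{MM2}.

\medskip\noindent{\bf Specialization Lemma} {\it The kernel of $\rho$ on $H^k$ is $(T_0-1)H^k$, and $\rho$ induces an injective morphism of mixed Hodge structures:
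$$H^k_1/NH^k_1\longrightarrow H^k(V).$$
The space $E^k=\rho(H^k)\cap W_kH^k(V)$ has codimension at most $\nu_k(V)$ in $W_kH^k(V)$.}
\medskip

\dem Set $\TT^*=\TT_0- V$. By lemma \ref{split}, the maps $H^j(\TT_0)\rightarrow H^j(\TT^*)$ are injective for $j\geq1$. So the Gysin sequence of $V\subset\TT_0$ and the Wang sequence of $\TT^*$ read as follows:
$$0\rightarrow H^{k+1}(\TT_0)\rightarrow H^{k+1}(\TT^*)\rightarrow H^k(V)(-1)\rightarrow0,$$
$$0\rightarrow(H^k_1/NH^k_1)(-1)\rightarrow H^{k+1}(\TT^*)\rightarrow\ker\left(N\,|\,H^{k+1}_1\right)\rightarrow0.$$
These are sequences of mixed Hodge structures. Indeed, let $K=f_*\QQ^H_{\CC^n}$ be the direct image in the derived category of mixed Hodge modules, and let $i$ and $j$ be the inclusions of $\{0\}$ and $\CC^*$ in $\CC$. The first sequence comes from the triangle $i^!K\rightarrow i^*K\rightarrow i^*j_*j^*K$, since $i^!K=R\Gamma(V)(-1)[-2]$ by base change and by the smoothness of $V$. The second one comes from the description of $i^*j_*$ as the cone of $N$ on unipotent nearby cycles (\cite{Sa}, \S2.24 and \S4.4; see also \cite{DS}, (1.4.3)).

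Both sequences are natural for the open embedding $V'\times D\rightarrow\TT_0$. For the product $V'\times D$, the Wang map followed by the residue is the identity, up to sign. Hence the composite map $H^k_1/NH^k_1\rightarrow H^k(V)$ is induced by $\pm\rho$.

By lemma \ref{split} again, $H^{k+1}(\TT_0)$ injects into $\ker(N\,|\,H^{k+1}_1)$. So it meets the first term of the Wang sequence trivially, and we obtain an exact sequence:
$$0\rightarrow H^k_1/NH^k_1\stackrel{\rho}{\longrightarrow}H^k(V)\rightarrow\frac{\ker(N\,|\,H^{k+1}_1)}{H^{k+1}(\TT_0)}\,(1)\rightarrow0.$$
This proves the first part, because $H^k/(T_0-1)H^k=H^k_1/NH^k_1$.

For a mixed Hodge structure, let $\epsilon$ be the total dimension of the graded pieces whose weight has the parity of $k$. This number is additive in exact sequences, and invariant under Tate twists. So it takes the same value on the kernel and on the cokernel of $N$. Using the last sequence in degrees $k$ and $k+1$, we find:
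$$\epsilon\left(H^k(V)/\rho(H^k)\right)\leq\epsilon\left(\ker(N\,|\,H^{k+1}_1)\right)=\epsilon\left(H^{k+1}_1/NH^{k+1}_1\right)\leq\epsilon\left(H^{k+1}(V)\right)=\nu_k(V).$$
The codimension of $E^k$ is at most the left-hand side. \qed

\begin{lem}\label{prim}
The map $\rho$ induces a surjective morphism of Hodge structures $P^k\rightarrow E^k$.
\end{lem}
\dem Morphisms of mixed Hodge structures are strict, so $E^k=\rho(M_kH^k_1)$. Let $x$ be an element of $M_k\cap W_w$ with $w>k$. For a monodromy filtration centred at $w$, the map $N:M_{k+2}\rightarrow M_k$ is onto. Hence there exists $y$ in $M_{k+2}\cap W_w$ such that $x-Ny$ lies in $M_k\cap W_{w-1}$. As $\rho N=0$, a descending induction on $w$ gives $E^k=\rho(M_kR^k_1)$. In $R^k_1$, we have $M_{k-1}\subset\im N$ and $\Gr^M_k=P^k\oplus N\Gr^M_{k+2}$. The result follows. \qed

\section{Proof of theorem \ref{main}}

We take $E=E^k$, whose codimension is bounded by the specialization lemma. If $(e_i)$, $(e'_i)$ are dual bases of a space $B$ on which $Q$ is nondegenerate, we write $c_B=\sum_ie_i\otimes e'_i$. This tensor is additive for orthogonal direct sums. The proof has two steps.

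\medskip\noindent{\bf Assertion 1:} {\it The cup product sends $(\rho\otimes\rho)(c_{R^k})$ to zero.}\medskip

The tensor $c_{R^k}$ is $\Gamma$-invariant, because $Q$ is. Its image under the cup product is an invariant class of $R^{2k}$, which is zero by lemma \ref{noinv}. We conclude since $\rho$ is a morphism of algebras.

\medskip\noindent{\bf Assertion 2:} {\it We have $(\rho\otimes\rho)(c_{R^k})=c_E$ for some polarization of $E$.}\medskip

The space $R^k$ is the orthogonal sum of $R^k_1$ and of a space on which $T_0-1$ is invertible, and $\rho$ is zero on the latter. By the Jacobson--Morozov theorem, $N$ belongs to an $\mathfrak{sl}_2$-triple of infinitesimal isometries of $R^k_1$. This gives a splitting $R^k_1=\bigoplus_aB_a$ of the filtration $M$, such that $NB_a\subset B_{a-2}$ and $Q(B_a,B_b)=0$ for $a+b\neq2k$. Therefore $c_{R^k_1}$ belongs to $\bigoplus_aB_a\otimes B_{2k-a}$.

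For $a<k$, the space $B_a$ lies in the image of $N$, so it is killed by $\rho$. Hence only the term $c_{B_k}$ survives under $\rho\otimes\rho$. Now $B_k$ is the orthogonal sum of $NB_{k+2}$ and of $B_k\cap\ker N$, which identifies with $P^k$. We obtain:
$$(\rho\otimes\rho)(c_{R^k})=(\rho\otimes\rho)(c_{P^k}).$$
By (H2), $Q$ is a polarization of $P^k$. So $P^k$ is the orthogonal sum of the kernel of $\rho$ and of a Hodge substructure $P'$. By lemma \ref{prim}, $\rho$ is an isomorphism from $P'$ to $E$. We carry the polarization of $P'$ to $E$, and the assertion follows. The two assertions together give the theorem. \qed

\section{Proof of theorem \ref{proj}}

Let $X$ be a realizable manifold of dimension $m$. We identify $H^*(X)$ with $H^*(V)$, and we denote by $h$ an ample class. Each $H^k(V)$ is pure of weight $k$, so $\nu_k(V)=0$ and $E^k=H^k(V)$ for every $k$.

\subsection{Betti numbers}

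Assume that (a) is false, and let $k$ be the least odd integer such that $H^k(X)\neq0$. Then $k\leq m$, and $H^k(X)$ is primitive. By the Hodge--Riemann relations, it is polarized by $Q_0(x,y)=\pm\int_Xxyh^{m-k}$. Let $Q_1$ be the polarization given by theorem \ref{main}, with dual bases $(e_i)$, $(e'_i)$. Write $Q_0(x,y)=Q_1(\alpha x,y)$, where $\alpha$ is an endomorphism of the Hodge structure $H^k(X)$. If $\alpha x=\lambda x$, then $Q_0(Cx,\overline x)=\lambda Q_1(Cx,\overline x)$. So the eigenvalues of $\alpha$ are positive, and:
$$\pm\int_X\Big(\sum_ie_ie'_i\Big)h^{m-k}=\sum_iQ_0(e_i,e'_i)=\tr\alpha>0.$$
This contradicts the vanishing of the Casimir class, and proves (a). If $b_2(X)=1$, theorem \ref{main} for $k=2$ says that $h^2=0$. So $m=1$, which proves (b).

\subsection{The signature}

We are going to construct an automorphism of $H^*(X;\RR)$ which reverses the orientation. The first step is to lift $H^*(X)$ to the generic fibre.

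\begin{lem}\label{retract}
The subalgebra $A=\ker(T_0-1)$ of $H^*$ is equal to $H^*_1$ and is contained in $R$. The algebra $R$ is the orthogonal sum of $A$ and of the ideal $I=R\cap\ker\rho$. The limit Hodge structure of $A^k$ is pure and polarized by $Q$, and $\rho:A\rightarrow H^*(X)$ is an isomorphism of algebras and of Hodge structures.
\end{lem}
\dem By the specialization lemma, $H^k_1/NH^k_1$ is isomorphic to $H^k(X)$, which is pure of weight $k$. Assume that $H^k_1\neq0$, and let $w\geq k$ be the largest integer such that $\Gr^W_wH^k_1\neq0$. The cokernel of $N$ on $\Gr^W_wH^k_1$ is a quotient of $H^k_1/NH^k_1$, and a Jordan block of size $l$ contributes to it in weight $w+l-1$. Hence $w=k$ and $N=0$. So $A^k=H^k_1=R^k_1=P^k$. The other statements follow from (H2) and from the specialization lemma. \qed

Let $G$ be the group of real points of the Zariski closure of $\Gamma$ in $GL(R)$. It is a Lie group with finitely many components, which acts on $R_\RR$ by automorphisms of graded algebra preserving $Q$. Let $u\in A^{2m}$ correspond to the class of a point of $X$. As $u$ has type $(m,m)$ in the limit, we may rescale $Q$ so that $Q(u,u)=1$. By lemma \ref{retract}, we then have:
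\begin{equation}\label{int}
\int_X\rho(x)=Q(x,u)\qquad\mbox{for every }x\in R^{2m}_\RR.
\end{equation}
Let $L$ be the real vector space spanned by the orbit $\Gamma u$. It is stable under $G$.

\begin{lem}\label{refl}
The $\Gamma$-module $L$ is irreducible and nontrivial, and $Q$ is nondegenerate on it. Exactly one of the $T_c$ with $c\neq0$ acts nontrivially on $L$. It acts as the reflection $s$ in a vector $\delta\in L$ such that $Q(\delta,\delta)=1$.
\end{lem}
\dem Write $R^{2m}_\RR$ as a sum of irreducible modules. The components of $u$ are fixed by $T_0$, and $A^{2m}$ has dimension one. So $u$ lies in a single summand, which is $L$. It is nontrivial by lemma \ref{noinv}, and $Q$ is nondegenerate on it since $Q(u,u)\neq0$.

As $T_0u=u$, some $T_c$ with $c\neq0$ acts nontrivially on $L$. By lemma \ref{split}, the ranks of the $T_c-1$ on $H^{2m}$ for $c\neq0$ add up to at most $1$. So $c$ is unique, and $T_c-1$ has rank one on $R^{2m}$. An isometry of a nondegenerate symmetric form with this property is the reflection in a non-isotropic vector $\delta$, and here $\delta\in L$. By the last part of (H2), the eigenline $\RR\delta$ is a Hodge substructure of the limit at $c$. So it has type $(m,m)$, and $Q(\delta,\delta)>0$. It remains to rescale $\delta$. \qed

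The next lemma is a real variant of Deligne's argument on the monodromy of Lefschetz pencils (\cite{We}, \S4.4).

\begin{lem}\label{dicho}
Either $G$ acts on $L$ through a finite group, or there exists $g\in G$ such that $gu=-u$.
\end{lem}
\dem Let $\gG\subset\mathfrak{so}(L)$ be the image of the Lie algebra of $G$, and assume that $\gG\neq0$. The conjugates of $\delta$ span $L$, so $\gG\delta\neq0$. Moreover $\gG\delta$ is orthogonal to $\delta$. We set $\Lambda=\RR\delta\oplus\gG\delta$, and we write $a\wedge b$ for the map $x\mapsto Q(a,x)b-Q(b,x)a$. For $\xi\in\gG$, evaluation on $\delta$ and on $\delta^\perp$ gives:
$$\xi-s\xi s=2\,\delta\wedge\xi\delta.$$
So $\gG$ contains the $\delta\wedge a$ for $a\in\gG\delta$, and also their brackets $\pm\,a\wedge b$. That is, it contains $a\wedge b$ for all $a,b$ in $\Lambda$.

Let us check that $\Lambda$ is $\gG$-stable and nondegenerate. Every $\xi\in\gG$ is the sum of $\delta\wedge\xi\delta$, whose image lies in $\Lambda$, and of an element $\xi_0\in\gG$ which kills $\delta$. As $\xi_0\eta\delta=[\xi_0,\eta]\delta$ for $\eta\in\gG$, we get the stability. The $\gG$-module $L$ is semisimple, since its socle is $G$-stable. So the radical $\Lambda_0$ of $\Lambda$ has a $\gG$-stable complement $\Lambda'$ in $\Lambda$. Let $\delta'$ be the component of $\delta$ in $\Lambda'$. For $z\in\Lambda_0$, the vector $z=(\delta\wedge z)(\delta')$ lies in $\Lambda'$. Hence $\Lambda_0=0$, and $\gG$ contains $\mathfrak{so}(\Lambda)$.

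Since $\dim\Lambda\geq2$, the orthogonal projection on $\Lambda$ is a linear combination of the squares $(a\wedge b)^2$, where $a,b$ run through an orthogonal basis of $\Lambda$. So this projection preserves the $\gG$-stable space $g\Lambda$, for every $g\in G$. Therefore $g\Lambda$ is the orthogonal sum of $g\Lambda\cap\Lambda$ and $g\Lambda\cap\Lambda^\perp$. The first summand is nondegenerate and stable under $\mathfrak{so}(\Lambda)$, so it is $0$ or $\Lambda$. Thus two conjugates of $\Lambda$ are equal or orthogonal, and $L$ is the orthogonal sum of the distinct conjugates $\Lambda_1,\dots,\Lambda_l$.

By lemma \ref{refl}, $\Gamma$ permutes the $\Lambda_i$ transitively, and the $T_c$ with $c\neq0$ preserve each of them. So $T_0$ permutes them transitively. It follows that the components $u_i$ of $u$ all satisfy $Q(u_i,u_i)=1/l>0$. The image of $G$ contains the identity component of $SO(\Lambda_i)$, which is transitive on the positive lines of $\Lambda_i$. It also contains the reflection in one of these lines, namely a conjugate of $s$. So it contains the reflection in $u_i$. The product of these $l$ reflections sends $u$ to $-u$. \qed

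\noindent{\bf Proof of (c):} There exists $g\in G$ such that $d=Q(gu,u)$ is negative. This is clear in the second case of lemma \ref{dicho}. In the first case, the sum of the finite orbit of $u$ is invariant, hence zero, while $Q(u,u)>0$. Now consider the algebra endomorphism of $H^*(X;\RR)$ given by:
$$\varphi=\rho\circ g\circ(\rho|_A)^{-1}.$$
By (\ref{int}), it multiplies the top class by $d$. So $\int_X\varphi(x)\varphi(y)=d\int_Xxy$ for $x,y$ in $H^m(X;\RR)$. Hence the intersection form is isomorphic to its opposite, and its signature is zero. \qed

\subsection{Curves and surfaces}

A realizable curve is rational by (a). Conversely, the affine quadric surface is a bundle of affine lines over $\PP^1$. A surface with $b_1=0$ and $b_2=2$ has $h^{2,0}=0$, and its intersection form is unimodular and indefinite, hence hyperbolic over $\QQ$. So all these surfaces have the same cohomology, and the example of section 8 shows that they are realizable. It remains to prove that a realizable surface $X$ has $b_2=2$.

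For $v\in L$, we define a self-adjoint endomorphism $\tau_v$ of $R^2_\RR$ by:
$$Q(\tau_vx,y)=Q(xy,v).$$
We have $\tau_{gv}=g\tau_vg^{-1}$ for $g\in G$. Set $\tau=\tau_u$. By (\ref{int}), $\tau$ is zero on $I^2_\RR$, where $I^2$ is the part of degree two of $I$. So it preserves $A^2_\RR\simeq H^2(X;\RR)$, on which $Q(\tau x,y)$ is the intersection form. The real classes of type $(2,0)+(0,2)$ and those of type $(1,1)$ are orthogonal for both forms. On the first space, $Q$ is negative definite and the intersection form is positive definite. On the second one, $Q$ is positive definite and the intersection form has signature $(1,h^{1,1}-1)$. Therefore $\tau$ is diagonalizable with image $A^2_\RR$. Counting multiplicities, it has one positive eigenvalue and $b_2-1$ negative ones.

If $gu=-u$ for some $g\in G$, then $\tau$ is conjugate to $-\tau$, and $b_2=2$. By lemma \ref{dicho}, we may thus assume that a subgroup $\Gamma'$ of finite index in $\Gamma$ fixes $u$. Then $\tau$ commutes with $\Gamma'$. The class $u$ has type $(2,2)$ in the limit. By the theorem of the fixed part, it also has type $(2,2)$ on $V_t$. So $\tau$ respects the Hodge structure of $R^2=W_2H^2(V_t)$. Its positive eigenline is then a real Hodge substructure of rank one, hence of type $(1,1)$. In particular this line is not isotropic, and $\Gamma'$ acts on it by $\pm1$.

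Let $B\subset R^2_\RR$ be the space of classes of type $(1,1)$ with a finite $\Gamma$-orbit. It is stable under $\tau$, it contains the positive eigenline, and $Q$ is positive definite on it. By the theorem of the fixed part, $B$ is stable under $\Gamma$, and its elements keep the type $(1,1)$ in the limit. Let $p$ be the orthogonal projection on $B^\perp$. The linear form $v\mapsto\tr(p\tau_v)$ on $L$ is $\Gamma$-invariant, so it is zero by lemma \ref{refl}. Hence $\tau$ has trace zero on $B^\perp$. As it has no positive eigenvalue there, it vanishes on $B^\perp$. So $A^2_\RR=\im\tau$ is contained in $B$, which means that $h^{2,0}(X)=0$. The signature of $X$ is then $2-b_2$, and (c) gives $b_2=2$. \qed

\section{Proof of theorem \ref{top}}

We identify $H^*(\Sigma)$ with $H^*(V)$, and we choose a smooth projective compactification $\overline V$ of $V$ with normal crossing boundary. Recall from \cite{De}, \S3.2, that the Hodge types $(p,q)$ of $H^k(V)$ satisfy $p,q\leq k$, and that the global logarithmic $k$-forms on $\overline V$ are closed and map isomorphically onto the $k$-th step of the Hodge filtration of $H^k(V;\CC)$. The line $H^2(V)$ has even weight, so its weight is $2$ or $4$. The pairings $H^k(V)\otimes H^{2m-k}(V)\rightarrow\QQ h^m$ are perfect, and they are morphisms of mixed Hodge structures.

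Assume that $h$ has weight $4$. Then $h^m$ has weight $4m$, and the weights of $H^k(V)$ are at least $4m-2(2m-k)=2k$. So $H^k(V)$ has type $(k,k)$, and $H^*(V;\CC)$ is the algebra of logarithmic forms on $\overline V$. Let $\omega$ be the form which represents $h$. As $\omega^m\neq0$, some tangent space of $V$ contains a complex subspace $\Lambda$ of dimension $2m$ on which $\omega^m$ is not zero. Restriction of forms gives a morphism from $H^*(V;\CC)$ to the exterior algebra of $\Lambda^*$, which is not zero on $h^m$. By Poincar\'e duality, every nonzero ideal contains $h^m$. So this morphism is injective, and $b_k\leq\binom{2m}{k}$.

Assume now that $h$ has weight $2$. The same pairings show that every $H^k(V)$ is pure of weight $k$. Theorem \ref{main} gives $h^2=0$, so $m=1$. We claim that $b_1=0$. If not, let $\alpha,\beta$ be holomorphic $1$-forms on $\overline V$. As $H^2(V)$ has type $(1,1)$, there is no nonzero logarithmic $2$-form, and $\alpha\wedge\beta=0$. So the image of the Albanese map of $\overline V$ is a curve. Let $X$ be its normalization. The morphism $\overline V\rightarrow X$ is surjective and the Albanese map factors through it, so $H^1(X)=H^1(\overline V)=H^1(V)$. Since the cup product on $H^1(V)$ is not zero, we also get $H^2(X)=H^2(V)$. Thus $X$ is a realizable curve of positive genus, which contradicts theorem \ref{proj}. \qed

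\section{Proof of proposition \ref{curves}}

The link between graded Gorenstein curves and differential forms is classical, and it is studied in detail in \cite{CY}. A direct computation is enough here. Let $Y=\{f_1=\dots=f_{n-1}=0\}$, where $x_i$ has weight $p_i$ and $f_j$ has degree $d_j$ and leading term $\overline{f_j}$. Set $e=\sum d_j-\sum p_i$. The $\overline{f_j}$ form a regular sequence, so they generate the ideal of leading terms of $(f_1,\dots,f_{n-1})$ (\cite{Bo}, lemma 3.1). As they generate a radical ideal, so do the $f_j$. Let $J_i$ and $\overline J_i$ be the Jacobian minors of the $f_j$ and of the $\overline{f_j}$ which omit the variable $x_i$. Since $Y$ is smooth, the formulas $\omega=(-1)^idx_i/J_i$ define a regular $1$-form on $Y$ without zeros.

Let $z$ be a local parameter at a point at infinity of $Y$. Write the maximum of the numbers $-\operatorname{ord}_z(x_i)/p_i$ as $b/a$ with $a,b$ positive integers, and let $i$ be an index where it is reached. Put $z=w^a$. The functions $\xi_l=w^{bp_l}x_l$ are holomorphic at $w=0$, and $\xi_i(0)\neq0$. The point $\xi(0)$ lies on the curve defined by the $\overline{f_j}$. This curve is reduced and stable under $\CC^*$, so it is smooth at $\xi(0)$. Its tangent line there is spanned by the Euler vector $(p_l\xi_l(0))_l$, and also by the vector of signed minors. Hence $\overline J_i(\xi(0))\neq0$, and we find:
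$$\omega=\pm\frac{w^{-bp_i}\left(-bp_i\xi_i(0)+O(w)\right)}{w^{-b(e+p_i)}\left(\overline J_i(\xi(0))+O(w)\right)}\,\frac{dw}{w},\qquad\mbox{so that}\qquad a\left(1+\operatorname{ord}_z\omega\right)=be.$$
Thus $1+\operatorname{ord}\omega$ has the sign of $e$ at every point at infinity. If $e>0$, then $\omega$ is holomorphic. Otherwise we use that the orders of $\omega$ add up to $2g-2$, where $g$ is the genus. If $e=0$, all of them are $-1$, and $Y\simeq\CC^*$. If $e<0$, all of them are at most $-2$, and $Y\simeq\CC$. The curve $\{x(x-1)y=1\}$ is a sphere with three punctures, so it is of none of these kinds. \qed

\section{An example}

We conclude with a smooth hypersurface of $\CC^5$ which has the cohomology of a rational ruled surface, as was announced in section 5.3. It is a deformation of one of the symplectic hypersurfaces found by Lehn, Namikawa and Sorger (\cite{LNS}).

Let $\langle\,,\rangle$ be a symplectic form on $\CC^4$, let $v\neq0$ be a vector, and let $e=\langle v,\cdot\rangle v$. This is a minimal nilpotent element of $\mathfrak{sp}_4$. Complete it to an $\mathfrak{sl}_2$-triple $(e,e_0,e_-)$, and consider the Slodowy slice $\mathcal S=e+\ker(\operatorname{ad}e_-)$. The weights of $\operatorname{ad}e_0$ on $\ker(\operatorname{ad}e_-)$ are $0,-1,-2$, with multiplicities $3,2,1$. So $\mathcal S\simeq\CC^6$. Let $V$ be a generic fibre of the adjoint quotient $(\chi_2,\chi_4):\mathcal S\rightarrow\CC^2$, where $\chi_2$ is given by the Killing form $\kappa$. We have:
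$$\chi_2(e+z)=2\kappa(e,z)+\kappa(z,z).$$
The first term is a nonzero multiple of the coordinate of weight $-2$, and the second one only depends on the coordinates of weight $0$. So the fibres of $\chi_2$ are isomorphic to $\CC^5$, and $V$ is a smooth hypersurface in one of them.

Grothendieck's simultaneous resolution $\widetilde{\mathcal S}$ of $\mathcal S$ is a trivial $C^\infty$ bundle over a Cartan subalgebra. One of its fibres is isomorphic to $V$. Its central fibre contains the Springer fibre $X$ of $e$, and this inclusion is a homotopy equivalence (\cite{Sl}, \S4.2; see also \cite{LNS}, \S5). So the algebraic maps $V\rightarrow\widetilde{\mathcal S}\leftarrow X$ induce isomorphisms of algebras and of mixed Hodge structures in cohomology. Here $X$ is the variety of pairs $(\ell,\Pi)$, where $\Pi$ is a Lagrangian plane containing $v$ and $\ell$ is a line in $\Pi$. It is the bundle $\PP(\mathcal O\oplus\mathcal O(-1))$ over $\PP(v^\perp/\CC v)=\PP^1$, that is, the blow-up of $\PP^2$ at one point.

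Thus $\PP^2$ is not realizable, but its blow-up is. If $x$ is the class of a line and $y$ that of the exceptional curve, then $x^2+y^2=0$, which is a relation of the kind predicted by theorem \ref{main}.

\begin{thebibliography}{MM2}

\bibitem[Bo]{Bo} P. Bonnet, {\it Relative cohomology of polynomial mappings}, arXiv preprint, February 2006.

\bibitem[Br]{Br} S. A. Broughton, {\it Milnor numbers and the topology of polynomial hypersurfaces}, Invent. Math. 92 (1988), 217--241.

\bibitem[CY]{CY} D. Chen, F. Yu, {\it Gorenstein singularities with $\mathbb G_m$-action and moduli spaces of holomorphic differentials}, arXiv:2507.09078.

\bibitem[De1]{De} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[De2]{We} P. Deligne, {\it La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[DN]{DN} A. Dimca, A. N\'emethi, {\it On the monodromy of complex polynomials}, Duke Math. J. 108 (2001), 199--209.

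\bibitem[DS]{DS} A. Dimca, M. Saito, {\it Monodromy at infinity and the weights of cohomology}, Compositio Math. 138 (2003), 55--71.

\bibitem[Jo]{Jo} J.-P. Jouanolou, {\it Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer (1973), 293--316.

\bibitem[LNS]{LNS} M. Lehn, Y. Namikawa, Ch. Sorger, {\it Slodowy slices and universal Poisson deformations}, Compositio Math. 148 (2012), 121--144.

\bibitem[MM1]{MM1} L. Maxim, J. Messina, {\it On the topology of fibers of complex polynomial maps}, arXiv:2608.04320.

\bibitem[MM2]{MM2} L. Maxim, J. Messina, {\it On the Hodge theory of fibers of complex polynomial maps}, arXiv:2611.36806.

\bibitem[NN]{NN} W. D. Neumann, P. Norbury, {\it Vanishing cycles and monodromy of complex polynomials}, Duke Math. J. 101 (2000), 487--497.

\bibitem[Sa]{Sa} M. Saito, {\it Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

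\bibitem[Sc]{Sc} W. Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem[Sl]{Sl} P. Slodowy, {\it Four lectures on simple groups and singularities}, Comm. Math. Inst. Rijksuniv. Utrecht 11 (1980).

\bibitem[SZ]{SZ} J. Steenbrink, S. Zucker, {\it Variation of mixed Hodge structure I}, Invent. Math. 80 (1985), 489--542.

\end{thebibliography}

\end{document}
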